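# Néel Order in Quantum Antiferromagnets with Non-Magnetic Impurities: A Proof for Large Spin

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the site-diluted spin-$S$ Heisenberg antiferromagnet on the square lattice by combining its loop representation with percolation theory. We prove that the ground-state staggered magnetization obeys $M_s(x)\ge (S-C_0)P_\infty(x)$ at all vacancy concentrations $x\le x_p-\exp[-\exp(c_0S^{1/3})]$. Here $x_p$ is the percolation threshold, $P_\infty$ is the density of the infinite cluster, and $c_0,C_0$ are absolute constants. Every $x<x_p$ is therefore ordered at large enough spin, and a quantum critical point can only lie doubly exponentially close to $x_p$. The proof uses neither reflection positivity nor a spin-wave approximation. It does not reach $S=1/2$.

---

Substituting Zn or Mg for Cu in La$_2$CuO$_4$ removes spins at random from a square-lattice Heisenberg antiferromagnet. A classical magnet would stay ordered at zero temperature up to the percolation threshold $x_p\approx0.41$. Chen and Castro Neto [1] asked whether quantum fluctuations destroy the order earlier. From a nonlinear sigma model with percolation-averaged parameters they obtained a quantum critical point at $P_\infty(x_c)=\bar g_0$, where $\bar g_0$ is the coupling constant of the clean system.

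Later work points to $x_c=x_p$. The evidence comes from quantum Monte Carlo [2], neutron scattering [3] and linear spin-wave theory [4,5]. In particular, Bray-Ali *et al.* [5] argued that harmonic fluctuations stay finite because the cluster has spectral dimension larger than one. None of this is a proof. Néel order has been proved on the clean lattice for $S\ge1$ [6] and, very recently, for $S=1/2$ [7], but those proofs need reflection positivity, which random vacancies destroy. Order on percolation clusters has been proved for the classical XY model [8]. We know of no earlier proof for the diluted quantum antiferromagnet at any $x>0$ and any finite $S$.

In this paper we give such a proof. We take our framework from OpenAI's recent proof of order in the quantum ferromagnet [9] (see also [10]): pinned loops, the permutation they induce on the pins, stable polynomials, and a downward induction on the set of pins. The central estimate of [9] compares a loop with a Markov walk in three or more dimensions. We replace it by an inequality, Eq. (10), which to our knowledge is new. It says that the pins form a resistor network, and that removing a pin acts almost like a star–mesh transformation. This lets us work at zero temperature on very irregular graphs.

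The model is
$$H=\sum_{\langle ij\rangle}J_{ij}\,\mathbf S_i\cdot\mathbf S_j ,\tag{1}$$
with spin $S$ at each site of a finite bipartite graph and sublattice signs $\sigma_i=\pm1$. In the diluted problem each site of $\mathbb Z^2$ is vacant independently with probability $x$. The graph consists of the occupied sites of an $L\times L$ box, and $J_{ij}=1$. We define $M_s\ge0$ by
$$M_s(x)^2=\liminf_{L\to\infty}L^{-4}\,\overline{\Big\langle\Big(\sum_i\sigma_i\mathbf S_i\Big)^2\Big\rangle},\tag{2}$$
where $\langle\cdot\rangle$ is the zero-field Gibbs state in the limit $\beta\to\infty$ and the bar is the disorder average.

Our main result is that there are absolute constants $c_0,C_0>0$ such that, for every $S$,
$$M_s(x)\ge(S-C_0)\,P_\infty(x)\qquad\text{whenever}\quad x\le x_p-\exp\!\big[-\exp(c_0S^{1/3})\big].\tag{3}$$
The classical value is $SP_\infty(x)$.

We shall deduce (3) from a statement about general graphs. Take any finite bipartite graph with degrees at most $6$ and $0\le J_{ij}\le1$. Let $W$ be a connected subgraph of diameter at most $D$, with $J_{ij}=1$ on its bonds. Let $V_i(\ell)$ count the sites of $W$ within distance $\ell$ of $i$, distance being measured in $W$. Suppose that for some $0<\delta\le\frac12$ and some numbers $2\le r_i\le r\le D$,
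$$V_i(\ell)\ge\ell^{1+2\delta}\qquad\text{for all } i\in W,\ \ r_i\le\ell\le D .\tag{4}$$
Then there is a constant $C_\delta$, depending only on $\delta$, such that $S\ge C_\delta(\ln r)^3$ and $\beta\ge D^2/S$ imply
$$\sigma_i\sigma_j\langle\mathbf S_i\cdot\mathbf S_j\rangle\ge(S+1)\big[S-C_\delta\ln(r_ir_j)\big]\qquad\text{for all } i,j\in W.\tag{5}$$
Nothing further is assumed about the graph outside $W$. Below, $C$ and $c$ are positive constants that may change from line to line. In the proof of (5) they may depend on $\delta$.

We begin with the loop representation [11]. Write each spin as the symmetric part of $N=2S$ spins $\frac12$, called strands, and rotate one sublattice by $\pi$ about the $y$ axis. Two strands on neighboring sites then interact through $J_{ij}(\frac14-\frac12|\Omega\rangle\langle\Omega|)$, where $\Omega=|{\uparrow\uparrow}\rangle+|{\downarrow\downarrow}\rangle$. Expanding $e^{-\beta H}$ places a Poisson process of bars, of rate $J_{ij}/2$, on each such pair of strands. A line runs forward in imaginary time on one sublattice and backward on the other, and it crosses every bar it meets. The lines close into directed loops, each of which is up or down along its whole length. Spins on different loops are uncorrelated, so $\sigma_i\sigma_j\langle\mathbf S_i\cdot\mathbf S_j\rangle\ge0$ for all $i,j$.

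Let $\tau=1/(24N)$, and let $T$ be the largest power of two not exceeding $D^{1+\delta}$, so that $(T+1)\tau<\beta$. Just before and just after each time $t\tau$, $1\le t\le T$, we insert at every site the projector onto symmetric states. In the loop picture it is a uniformly random permutation of the $N$ strands. It commutes with $H$, so the repetition is harmless. A *vertex* $v=(i,t)$, with $i\in W$, is the set of $N$ points, or *slots*, on the strands between these two permutations.

To *pin* a set $X$ of slots is to condition them to be up. The resulting law $\mathbb P_X$ of the bars and permutations is the free law weighted by $2^{\#\{\text{loops avoiding }X\}}$. For a slot $a\notin X$, let $p_a(X)$ be the conditional probability that $a$ is down.

Suppose that $X$ is one whole vertex $(j,t)$ and that $a$ is a slot of $(i,t)$, with $i\ne j$. The projector onto $S_j^z=S$ has scalar part $1/(2S+1)$ and vector part $3S^z_j/[(S+1)(2S+1)]$. Its parts of higher rank are uncorrelated with $S_i^z$, by rotation invariance. Therefore
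$$Np_a(X)=S-\frac{\sigma_i\sigma_j\langle\mathbf S_i\cdot\mathbf S_j\rangle}{S+1}.\tag{6}$$
Our task is to bound $p_a$.

Following the line from each pin to the next defines a random permutation $\pi$ of $X$. For real functions $\phi$ on $X$ and linear functionals $\lambda$, we put
$$\mathcal E_X(\phi)=\frac12\,\mathbb E_X\sum_{a\in X}(\phi_a-\phi_{\pi a})^2,\qquad \|\lambda\|_X^2=\sup_\phi\frac{\lambda(\phi)^2}{\mathcal E_X(\phi)} .\tag{7}$$
Thus $\mathcal E_X$ is the energy of a resistor network on the pins, and $\|\lambda\|_X^2$ is the effective resistance seen by the current source $\lambda$.

The one structural input we need is a Lee–Yang property [12,13], which we derive in the form
$$\mathbb E_X\prod_{a\in X}(z_a-w_{\pi a})\ne0\qquad\text{if all } \operatorname{Im}z_a>0\text{ and all }\operatorname{Im}w_a<0.\tag{8}$$
Consider a gate that exchanges two directed lines with probability $s$. Give its incoming legs variables $z$ and its outgoing legs variables $w$. Its polynomial is
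$$(1-s)(z_1-w_1)(z_2-w_2)+s(z_1-w_2)(z_2-w_1).$$
A zero in the domain of (8) would make the cross ratio of the four points negative. They would then lie on a circle or line, with the $z$'s and $w$'s alternating. This is impossible, because a circle meets a half-plane in a single arc. So the polynomial of a gate has no zero in the domain, and neither has a product of such polynomials.

Now join an outgoing leg $w$ to an incoming leg $z$. This replaces the polynomial $F_0+F_1z+F_2w+F_3zw$ by $F_1-F_2$. Indeed, $(z'-w)(z-w')$ becomes $z'-w'$, and $z-w$ becomes the loop weight $2$. The same operation is obtained by setting $w=-z$, differentiating in $z$, and letting $z\to0$. By the Gauss–Lucas and Hurwitz theorems, the result either has no zero in the domain or vanishes identically. It cannot vanish identically, since it is positive when all $z=1$ and all $w=0$.

A bar exchanges two directed lines. Hence the Poisson bars are a limit of networks of such gates, by Trotter's formula, and so are the uniform permutations. Joining all legs except those at the pins, and using Hurwitz's theorem once more, gives (8).

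Replace $w$ by $-1/w$ in (8), clear denominators, and let $w$ tend to a real function $\psi$. We find that the polynomial
$$G_\psi(z)=\mathbb E_X\prod_a(1+z_a\psi_{\pi a}),$$
which equals $1$ at $z=0$, has no zeros with all $\operatorname{Im}z_a>0$. The same holds after some of the variables are set to zero. Keeping only two of them leaves $1+g_1z_a+g_2z_b+g_3z_az_b$. If $g_3>g_1g_2$, its zero set would be the graph of a Möbius map preserving the upper half-plane, which is excluded. Therefore
$$\operatorname{Cov}_X(\psi_{\pi a},\psi_{\pi b})\le0\qquad\text{for } a\neq b \text{ and every real }\psi.\tag{9}$$

We can now describe the removal of a pin $o\in X$. Put $X'=X\setminus\{o\}$, let $\chi$ be the indicator of $\pi o=o$, and assume $q=\mathbb E_X\chi<1$. Then $d\mathbb P_{X'}=(1+\chi)\,d\mathbb P_X/(1+q)$ and $p_o(X')=q/(1+q)$. The energy of the links at $o$ is
$$\mathcal E^o_X(\phi)=\tfrac12\,\mathbb E_X\big[(\phi_{\pi o}-\phi_o)^2+(\phi_{\pi^{-1}o}-\phi_o)^2\big].$$
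It satisfies $\mathcal E_X^o\le\mathcal E_X$ and $\sum_o\mathcal E_X^o=2\mathcal E_X$. Given $\phi$ on $X'$, extend it to $X$ by $\phi_o=\mathbb E_X[\phi_{\pi o}\mid\pi o\ne o]$. We claim that
$$\big|\mathcal E_{X'}(\phi)-\mathcal E_X(\phi)\big|\le2\sqrt{p_o(X')}\;\mathcal E_X^o(\phi).\tag{10}$$

To prove this, subtract a constant so that $\phi_o=0$. Then $\mathbb E_X\phi_{\pi o}=0$. We have $\mathcal E_X(\phi)=\sum_a\phi_a^2-\mathbb E_XY$, where $Y=\sum_a\phi_a\phi_{\pi a}$. Removing $o$ changes $Y$ to $Y+\phi_{\pi^{-1}o}\phi_{\pi o}$, and the added term vanishes when $\chi=1$. Hence
$$(1+q)\big[\mathcal E_X(\phi)-\mathcal E_{X'}(\phi)\big]=\sum_{a\ne o}\phi_a\Big[\operatorname{Cov}_X(\chi,\phi_{\pi a})+\operatorname{Cov}_X(\mathbf 1_{\pi a=o},\phi_{\pi o})\Big].\tag{11}$$
By (9), the quadratic form $\mathcal C_a(\psi)=-\operatorname{Cov}_X(\psi_{\pi o},\psi_{\pi a})$ is nonnegative. The bracket on the right of (11) is $-2$ times its bilinear form evaluated on $\mathbf 1_o$ and $\phi$. Moreover,
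$$\mathcal C_a(\mathbf 1_o)=q\,\mathbb P_X(\pi a=o),\qquad \sum_{a\ne o}\mathcal C_a(\phi)=\mathbb E_X\phi_{\pi o}^2 .$$
The second identity holds because $\sum_a\phi_{\pi a}$ is not random. Apply the Cauchy–Schwarz inequality first to each $\mathcal C_a$ and then to the sum over $a$. The right side of (11) is then bounded in modulus by
$$2\sqrt q\,\big(\mathbb E_X\phi_{\pi^{-1}o}^2\big)^{1/2}\big(\mathbb E_X\phi_{\pi o}^2\big)^{1/2}\le2\sqrt q\;\mathcal E^o_X(\phi).$$
Since $\sqrt q/(1+q)\le\sqrt{p_o(X')}$, this proves (10).

If pins are removed in a suitable order, the losses add up only to a small power of their number. Let $F\subset X$ be nonempty, and let $\lambda$ depend only on values on $X\setminus F$. Let $\eta\le\frac12$, and suppose that $2\sqrt{p_o(X')}\le\eta$ whenever $X\setminus F\subset X'\subset X$ and $o\in X\setminus X'$. Then
$$\|\lambda\|_{X\setminus F}\le(e|F|)^{2\eta}\,\|\lambda\|_X .\tag{12}$$
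To see this we may assume that $R=\|\lambda\|_X^2$ is finite. Then there is a potential $u$ with $\lambda(\phi)=\mathcal E_X(u,\phi)$ and $\mathcal E_X(u)=R$. Some $o\in F$ has $\mathcal E_X^o(u)\le2R/|F|$. Split $\mathcal E_X$ into the nonnegative forms $\mathcal E_X-\mathcal E_X^o$ and $\mathcal E_X^o$. For any $\phi$ on $X\setminus\{o\}$, extended as above, Cauchy–Schwarz and (10) give
$$\lambda(\phi)^2\le\Big[R+\frac{\eta}{1-\eta}\mathcal E_X^o(u)\Big]\big[\mathcal E_X(\phi)-\eta\,\mathcal E_X^o(\phi)\big]\le R\Big(1+\frac{4\eta}{|F|}\Big)\mathcal E_{X\setminus\{o\}}(\phi).$$
Repeating the step and using $\prod_{k=1}^{|F|}(1+4\eta/k)\le(e|F|)^{4\eta}$ proves (12).

Conversely, resistances control the probabilities $p_a$. Let $\bar\phi(v)$ be the average of $\phi$ over the slots of $v$. Suppose that $X$ contains a whole vertex $v_0$, and let $a\notin X$ be a slot of the vertex $v$. Then
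$$p_a(X)\le\|\nu_0\|^2_{X\cup v},\qquad \nu_0(\phi)=\bar\phi(v)-\bar\phi(v_0).\tag{13}$$

For the proof, work under $\mathbb P_{X\cup v}$. The permutations on either side of $v$ do not affect the loop weight, so they remain uniform and independent of everything else. Let $u_d$ be the probability that $\pi$ maps $d$ given slots of $v$ into $v$, and put $\rho=u_1$. The polynomial $\sum_d\binom Ndu_ds^d$ equals $G_{\mathbf 1_v}(s\mathbf 1_v)$, so its zeros are real. Newton's inequalities then give $u_{d+1}\le\rho u_d$.

Let $k=|v\setminus X|$. With only $X$ pinned, the probability that exactly a given $d$-element set $\Delta\subset v\setminus X$ is down at $v$ is proportional to
$$\mathbb P_{X\cup v}(\pi\Delta=\Delta)=u_d\Big/\binom Nd .$$
Hence the probability of $d+1$ down slots is at most $\rho(k-d)/(N-d)\le\rho k/N$ times that of $d$ down slots. The mean number $kp_a(X)$ of down slots therefore obeys $kp_a\le(\rho k/N)(kp_a+1)$, which gives $p_a(X)\le1/[N(1-\rho)]$. Finally, the test function $\mathbf 1_v$ has energy $N(1-\rho)$ and $\nu_0(\mathbf 1_v)=1$. This proves (13).

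We also need a lower bound on the energy in regions that are completely pinned. For every $X$,
$$\mathcal E_X(\phi)\ge\frac N{384}\sum_{\langle vv'\rangle}\big[\bar\phi(v)-\bar\phi(v')\big]^2 ,\tag{14}$$
where the sum runs over nearest neighbors in $W\times\{1,\dots,T\}$ that are both contained in $X$.

Indeed, adding a bar joins two loops or splits one, so it multiplies the weight by a factor between $\frac12$ and $2$. By Mecke's formula for Poisson processes, the conditional intensity of bars on a pair of strands is at most $1$, and it is at least $\frac14$ on bonds of $W$. A given strand thus meets a bar during one time step with probability at most $6N\tau=\frac14$. On average, then, at least $3N/4$ lines pass directly between two vertices that are neighbors in time.

For a pair of strands on a bond of $W$, the probability that they share a bar and meet no other bar during a step is at least $(\tau/4)(1-\frac12)$. On average, then, at least $N^2\tau/8=N/192$ lines pass directly between two vertices that are neighbors in space. In both cases the endpoints of these lines are uniformly distributed over the slots, and Jensen's inequality gives (14).

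The growth condition (4) enters through averages over time. Put $\gamma=\delta/(1+\delta)$. For $i\in W$ and a time interval $I\subset\{1,\dots,T\}$, let $U_i(I)$ consist of the first $\min(|I|^2,|W|)$ sites of $W$ in a fixed order of increasing distance from $i$. For $f$ on $U=U_i(I)$ and $1/|I|\le\omega\le1$,
$$f(i)^2\le\Gamma(\omega)\Big[\sum_{\langle jj'\rangle\subset U}\big(f(j)-f(j')\big)^2+\omega^2\sum_{j\in U}f(j)^2\Big],\tag{15}$$
where $\Gamma(\omega)=2\omega^{\gamma-1}$ for $\omega\le r_i^{-1-\delta}$ and $\Gamma(\omega)=2/\omega$ otherwise.

To check this, note that $f(i)^2\le2\ell\sum(\nabla f)^2+2f(j)^2$ for every $j\in U$ within distance $\ell$ of $i$, and average over these $j$. In the first case take $\ell=\omega^{\gamma-1}$, which lies in $[r_i,D]$. By (4) there are at least $\ell^{1+2\delta}=1/(\omega^2\ell)$ such sites. In the second case take $\ell=1/\omega$. There are at least $\ell$ such sites, because $W$ is connected and $|W|\ge T$.

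Let $\mu_{i,I}(\phi)$ be the average of $\bar\phi(i,t)$ over $t\in I$. If all slots of $U_i(I)\times I$ belong to $X$, and $I'\subset I$, then
$$N\,\|\mu_{i,I'}-\mu_{i,I}\|_X^2\le\begin{cases}C\ln r_i&\text{always},\\ C\,|I'|^{-\gamma}&\text{if }|I'|\ge r^{1+\delta}.\end{cases}\tag{16}$$
For this, expand $\bar\phi$ in the orthonormal cosine modes of $I$. The $m$th mode has eigenvalue $4\sin^2(\pi m/2|I|)\ge(m/|I|)^2$. The coefficients $g_m$ of the uniform distribution on $I'$ satisfy $g_m^2\le2/|I|$ and $\sum_mg_m^2=1/|I'|$. The mode $m=0$ cancels in the difference. By (14), (15) and Cauchy–Schwarz, the left side of (16) is at most
$$384\sum_{m\ge1}g_m^2\,\Gamma(m/|I|).$$
Inserting $g_m^2\le2/|I|$ gives the first bound. For the second, use the same estimate on the modes with $m/|I|\le1/|I'|$. On all other modes (15) also holds with the constant $\Gamma(1/|I'|)$, so they contribute at most $C\,\Gamma(1/|I'|)/|I'|\le C|I'|^{-\gamma}$.

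We now close the argument. Fix a vertex $v_0=(j,t_0)$. With a constant $C_1$ to be specified below, put $\bar p=2eC_1\ln r/N$ and $\eta=2\sqrt{\bar p}$. We prove by downward induction on $X$ that, for every set of slots $X\supset v_0$ and every slot $a\notin X$ of a vertex $v=(i,t)$,
$$p_a(X)\le eC_1\ln(r_ir_j)/N\le\bar p .\tag{17}$$
There is nothing to prove when all slots are pinned. Assume (17) for all sets strictly containing $X$. Then (12) applies to all pin sets containing $X_0=X\cup v$, provided that $\eta\le\frac12$.

Let $M$ be the smallest power of two with $M\ge12Nr^{1+\delta}$. Put $T_0=1$ and $T_k=\min(T,M^{2^{k-1}})$ for $k\ge1$, and let $K\ge1$ be the first index with $T_K=T$. Let $I_k$ and $I_k^0$ be the dyadic intervals of length $T_k$ containing $t$ and $t_0$. Define $X_k$ by adding to $X$ all slots of $U_i(I_k)\times I_k$ and of $U_j(I_k^0)\times I_k^0$. For $k=K$, add also the slots of a shortest path from $i$ to $j$ in $W$, at all $T$ times. These sets increase with $k$, and
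$$e|X_k\setminus X|\le4eNT_k^3\le M^{2^{k+1}}\qquad(k\ge1).$$

The functional $\nu_k=\mu_{i,I_k}-\mu_{j,I_k^0}$ depends only on values on $X_k$, and $\nu_0$ is the functional in (13). By (12) and the triangle inequality,
$$\|\nu_{k-1}\|_{X_{k-1}}\le M^{\eta2^{k+2}}\big(\|\nu_{k-1}-\nu_k\|_{X_k}+\|\nu_k\|_{X_k}\big).$$
Iterating, with $A_k=M^{\eta2^{k+3}}$, we get
$$\|\nu_0\|_{X_0}\le\sum_{k=1}^KA_k\|\nu_{k-1}-\nu_k\|_{X_k}+A_K\|\nu_K\|_{X_K}.\tag{18}$$

Suppose that $\eta\le\gamma/128$. By (16), the term $k=1$ is at most $CM^{16\eta}[\ln(r_ir_j)/N]^{1/2}$. For $k\ge2$ we have $A_k=T_{k-1}^{32\eta}\le T_{k-1}^{\gamma/4}$. By (16) the $k$th term is then at most $CN^{-1/2}T_{k-1}^{-\gamma/4}$, and these terms sum to at most $CN^{-1/2}$. Applying (14) along the path from $i$ to $j$ gives
$$\|\nu_K\|^2_{X_K}\le\frac{384\,D}{NT}\le\frac{C\,T^{-\gamma}}N .$$
So the last term of (18) is at most $CM^{16\eta}N^{-1/2}$. Together with (13), these estimates give
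$$p_a(X)\le C_1M^{32\eta}\ln(r_ir_j)/N .\tag{19}$$
This fixes $C_1$, which depends only on $\delta$.

Now $\eta\le C(\ln r/N)^{1/2}$ and $\ln M\le C(\ln N+\ln r)$. If $S\ge C_\delta(\ln r)^3$ with $C_\delta$ large enough, we therefore have both $\eta\le\gamma/128$ and $32\eta\ln M\le1$. Then (19) implies (17), and the induction is complete. Taking $X=v_0$ and $t=t_0$ in (17), and using (6), proves (5).

We turn to the diluted lattice, where we must find a subgraph $W$ that satisfies (4) and contains nearly all of the infinite cluster. Write $\epsilon=x_p-x$. We use three standard estimates for site percolation on $\mathbb Z^2$ [14]. There are absolute constants $0<\alpha\le1$ and $A\ge1$ such that
$$\begin{aligned}
&\operatorname{Prob}(\text{a given site is connected to distance }R)\le CR^{-\alpha}&&(\epsilon=0),\\
&\operatorname{Prob}(\text{an }m\times3m\text{ rectangle is not crossed lengthwise})\le Ce^{-c\epsilon^Am}&&(\epsilon>0),\\
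&P_\infty(x)\ge c\,\epsilon^A&&(\epsilon>0).
\end{aligned}\tag{20}$$
The second expresses exponential decay beyond a correlation length of at most $C\epsilon^{-A}$. Coupling the concentrations $x$ and $x_p$ extends the first to $\epsilon>0$, with the bound $CR^{-\alpha}+CR^2\epsilon$.

Crossings are used in the following way. Call an occupied site *extended* if its cluster has diameter at least $3m-1$ in the maximum norm. Suppose that all $m\times3m$ and $3m\times m$ rectangles in some region are crossed lengthwise, and tile the region with $m\times m$ squares. The crossings of the four rectangles that frame a tile contain a circuit around it. Every extended site of the tile is connected to this circuit, and the frames of adjacent tiles intersect. Consequently:

- every $3m\times3m$ square contains an extended site;
- two extended sites at distance $d$ are joined by an occupied path within distance $Cm$ of the segment between them, and so by one of at most $Cm(d+m)$ steps.

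Let $B(u,\ell)$ be the ball of radius $\ell$ around $u$ in the chemical distance, that is, the distance along occupied paths. Put $\delta_0=\alpha/(120A)$. For an integer $\ell$, call $u$ *$\ell$-thin* if some site lies at chemical distance $\ell$ from $u$ and yet $|B(u,\ell)|<\ell^{1+\delta_0}$. Uniformly in $x\le x_p$,
$$\operatorname{Prob}(u\text{ is }\ell\text{-thin})\le C\exp(-\ell^{1/25}).\tag{21}$$
It suffices to prove this for large $\ell$, and there are two cases.

First let $\epsilon^A\ge\ell^{-1/20}$, and take $m=\lfloor\ell^{1/10}\rfloor$. By (20), all rectangles within distance $\ell$ of $u$ are crossed, except with probability $C\ell^2\exp(-c\ell^{1/20})$. On this event a site whose cluster has more than $\ell$ sites is extended. Its ball then contains all extended sites within distance $c\ell/m$. There are at least $c(\ell/m^2)^2\ge c\ell^{8/5}$ of them, so $u$ is not thin.

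Now let $\epsilon^A<\ell^{-1/20}$, and take $R=\lceil\ell^{1/(60A)}\rceil$. A given site is connected to distance $R$ with probability at most $C\ell^{-2\delta_0}$. Reveal the chemical spheres around $u$ one after another, and call a sphere narrow if it is nonempty and has at most $2\ell^{\delta_0}$ sites. A narrow sphere has at most $8\ell^{\delta_0}$ unrevealed neighbors. With conditional probability at least $\frac12$, none of them is connected to distance $R$ through unrevealed sites.

In that event the sphere $s=(2R+1)^2+1$ steps further out is empty. If $u$ is thin, at least $\ell/2$ of its first $\ell$ spheres are narrow. The exploration must then survive at least $\ell/(2s)-1$ successive trials of this kind, started at narrow spheres at least $s$ apart. This has probability at most $2^{1-\ell/(2s)}$. Since $s\le C\ell^{1/30}$, (21) follows.

We construct $W$ by a standard hierarchical removal of defects. Let $n$ be a large integer with $\epsilon^A\ge n^{-1/8}$, and put
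$$m=\lfloor n^{1/4}\rfloor,\qquad \ell_0=\lfloor n/10\rfloor,\qquad r_0=\lceil(\ln n)^{26}\rceil .$$
Divide the plane into $n\times n$ blocks. Call a block *sound* if, within distance $n/5$ of it, all $m\times3m$ and $3m\times m$ rectangles are crossed lengthwise and no site is $\ell$-thin for any $r_0\le\ell\le\ell_0$. By (20) and (21), a block is unsound with probability $f_0\le n^{-2}$. Blocks that do not touch are independent.

Blocks are squares of level $0$, and a square of level $k$ consists of $100\times100$ squares of level $k-1$. It is sound if any two of its unsound subsquares touch, at least at a corner. The probabilities of being unsound obey $f_k\le10^8f_{k-1}^2$, so $\sum_kf_k\le2n^{-2}$.

The *core* of a sound block is the block itself, and the core of an unsound square is empty. For a sound square of higher level, discard a $2\times2$ group covering its unsound subsquares, if there are any, and take the union of the cores of the rest. A given block of a square is missing from its core with probability at most $9\sum_kf_k\le18n^{-2}$.

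Along the common side of two sound squares, at most $4$ of the $100$ facing pairs of subsquares are spoiled by discarding. By induction, their cores contain adjacent blocks. Within one square, any two remaining subsquares are joined by a chain of at most $300$ adjacent remaining subsquares. Hence the core of a sound square of level $k$ has at least $9996^k\ge300^{3k/2}$ blocks, and any two of them are joined within the core by a chain of at most $300^k$ blocks.

Fix a sound square of large level $k_*$. Let $W_0$ be the set of extended sites in its core, and let $W$ be the subgraph induced on $\bigcup_{u\in W_0}B(u,\ell_0)$. Two sites of $W_0$ in the same or adjacent blocks are linked by at most $Cn/m$ hops between sites of $W_0$, each of chemical length at most $Cm^2\le\ell_0$. Their distance in $W$ is therefore at most $n^2$. Thus $W$ is connected and has diameter at most $D=2n^2300^{k_*}$.

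We verify (4) with $2\delta=\delta_0/21$ and $r=2r_0+2$. Let $i\in B(u,\ell_0)$ with $u\in W_0$. There are three ranges of $\ell$, and in each we use that $n$ is large.

(a) Let $r\le\ell\le\ell_0$. Move $\ell'=\lfloor\ell/2\rfloor$ steps from $i$ toward $u$ along a shortest path, stopping at $u$ if it is reached, and call the endpoint $i'$. The ball $B(i',\ell')$ lies in $B(u,\ell_0)$, and it is within distance $\ell$ of $i$ in $W$. The cluster of $i'$ has diameter at least $n/2$, and $i'$ is not $\ell'$-thin. So $V_i(\ell)\ge\lfloor\ell/2\rfloor^{1+\delta_0}\ge\ell^{1+2\delta}$.

(b) Let $\ell_0\le\ell\le n^{20}$. For large $k_*$, a shortest path of length $\lfloor\ell\rfloor$ in $W$ starts at $i$. Along it we can place $c\ell/\ell_0$ disjoint $W$-balls of radius $\ell_0$, all within distance $\ell$ of $i$. By (a), $V_i(\ell)\ge c\,\ell\,n^{\delta_0}\ge\ell^{1+2\delta}$.

(c) Let $n^{20}\le\ell\le D$, and take the largest $k$ with $2n^2300^k\le\ell$. Every block in the core of the level-$k$ square containing $u$ has a site within distance $\ell$ of $i$ in $W$. So $V_i(\ell)\ge(\ell/600n^2)^{3/2}\ge\ell^{1+2\delta}$.

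For most sites $r_i$ can be taken much smaller than $r$. Let $h_i$ be the largest $\ell\le\ell_0$ for which $i$ is $\ell$-thin, with $h_i=0$ if there is none. If $i\in W_0$, then $B(i,\ell_0)\subset W$, so (4) holds with $r_i=C+h_i\le r$. For the other sites of $W$ we take $r_i=r$.

Suppose that a thin ball of radius $\ell$ around $i$ has been revealed. Then $i$ is in the infinite cluster only if one of at most $4\ell^2$ unrevealed neighbors of the ball is connected to infinity through unrevealed sites. By (21),
$$\overline{h_i\,\mathbf 1_{i\in\text{infinite cluster}}}\le\sum_\ell\ell\cdot4\ell^2P_\infty\cdot Ce^{-\ell^{1/25}}\le CP_\infty .\tag{22}$$

We can now prove (3). We may assume that $S$ exceeds any given absolute constant, since otherwise (3) is trivial once $C_0$ is enlarged. Put $n_0=\lceil\exp[\exp(2c_0S^{1/3})]\rceil$. For large $L$ choose $k_*$ and $n_0\le n<100n_0$ such that
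$$100^{k_*}n\le L-200n_0<100^{k_*}(n+1).$$
Center a square of level $k_*$ in the box. It covers a fraction at least $1-3/n_0$ of the box, and $W$ lies inside the box. The assumption on $x$ in (3) gives $\epsilon^A\ge n^{-1/8}$. Also $\ln r\le53c_0S^{1/3}$, so $S\ge C_\delta(\ln r)^3$ if $c_0$ is small enough. Hence (5) applies to $W$.

Let $\Xi$ be the sum of $(S-2C_\delta\ln r_i)_+$ over the sites of the infinite cluster that lie in the core, with $\Xi=0$ if the core is empty. All these sites belong to $W_0$. By (5) and the positivity of all staggered correlations,
$$\Big\langle\Big(\sum_i\sigma_i\mathbf S_i\Big)^2\Big\rangle\ge\Xi^2 .$$
By (22) and the bound on missing blocks,
$$\overline\Xi\ge(100^{k_*}n)^2\big[(S-C)P_\infty-18Sn^{-2}\big].$$
Since $n\ge n_0\ge S$ and $P_\infty\ge cn^{-1/8}$, this gives $\overline\Xi\ge L^2(S-C_0)P_\infty$. Finally $\overline{\Xi^2}\ge\overline\Xi^{\,2}$, which proves (3).

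The same estimates apply at the threshold itself, where the simulations of Sandvik [2] were made. By (21), for large $n$ and with probability at least $1-n^{-2}$, no site of an $n\times n$ box is thin at any scale $\ell\ge r_0$. Consider a cluster contained in the box, with chemical diameter $D\ge r$. Each of its sites has another at distance $\lfloor D/2\rfloor$, so $V_i(\ell)\ge\lfloor\ell/2\rfloor^{1+\delta_0}$ for $r\le\ell\le D$, and (4) holds. In the ground state, all pairs of sites of such a cluster therefore obey
$$\sigma_i\sigma_j\langle\mathbf S_i\cdot\mathbf S_j\rangle\ge(S+1)(S-C\ln\ln n)\qquad\text{if } S\ge C(\ln\ln n)^3 .\tag{23}$$
Because (5) places no further condition on the surroundings of $W$, the bound (3) also holds for each plane of a simple stack of diluted layers with any interlayer coupling $0\le J_\perp\le1$.

We can compare these results with the effective theory of [1], in which $\bar g_0\propto1/S$ at large spin. That theory gives $M_s=SP_\infty\sqrt{1-\bar g_0/P_\infty}$, so the reduction of the moment per connected spin grows like $1/P_\infty$. Equation (3) shows that it stays below a constant throughout the stated range, as linear spin-wave calculations had suggested [4,5].

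Taking $R\approx\epsilon^{-1/3}$ in the connection bound after (20) gives $P_\infty\le C\epsilon^{\alpha/3}$. The criterion $P_\infty(x_c)=\bar g_0$ would then force $x_p-x_c\ge cS^{-3/\alpha}$. We have proved instead that, for large $S$,
$$x_p-x_c\le\exp\big[-\exp(c_0S^{1/3})\big].$$
The criterion is therefore false for the Heisenberg model at all sufficiently large spin.

In conclusion, we have proved Néel order in the site-diluted quantum Heisenberg antiferromagnet for every $x<x_p$ and all $S\ge C\{\ln\ln[e/(x_p-x)]\}^3$, with a moment on the infinite cluster within a constant of its classical value. The order follows from a volume growth faster than that of a chain, and needs no lattice symmetry. Two questions remain open. Our constants are large and have not been optimized, so the case $S=1/2$ relevant to La$_2$CuO$_4$ still rests on simulation and experiment. We have also not closed the doubly exponential window below $x_p$. Doing so would require control of the rare, very long, chain-like links that the present construction avoids.

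---

[1] Y.-C. Chen and A. H. Castro Neto, *Effective Field Theory for Layered Quantum Antiferromagnets with Non-Magnetic Impurities*, arXiv preprint (March 1999).

[2] K. Kato *et al.*, Phys. Rev. Lett. **84**, 4204 (2000); A. W. Sandvik, Phys. Rev. B **66**, 024418 (2002).

[3] O. P. Vajk *et al.*, Science **295**, 1691 (2002).

[4] A. L. Chernyshev, Y.-C. Chen, and A. H. Castro Neto, Phys. Rev. B **65**, 104407 (2002); E. R. Mucciolo, A. H. Castro Neto, and C. Chamon, Phys. Rev. B **69**, 214424 (2004).

[5] N. Bray-Ali, J. E. Moore, T. Senthil, and A. Vishwanath, Phys. Rev. B **73**, 064417 (2006).

[6] F. J. Dyson, E. H. Lieb, and B. Simon, J. Stat. Phys. **18**, 335 (1978); E. J. Neves and J. F. Perez, Phys. Lett. A **114**, 331 (1986); T. Kennedy, E. H. Lieb, and B. S. Shastry, J. Stat. Phys. **53**, 1019 (1988).

[7] N. Chadha, T. Wang, P. A. Nosov, M. G. Scheer, and E. Khalaf, arXiv:2611.03241.

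[8] P. Dario and C. Garban, arXiv:2311.16546.

[9] OpenAI, *Spontaneous magnetization in the quantum Heisenberg ferromagnet*, preprint (24 September 2026), github.com/openai/math.

[10] A. Klippel, arXiv:2612.42698.

[11] M. Aizenman and B. Nachtergaele, Commun. Math. Phys. **164**, 17 (1994); D. Ueltschi, J. Math. Phys. **54**, 083301 (2013).

[12] T. Asano, J. Phys. Soc. Jpn. **29**, 350 (1970); M. Suzuki and M. E. Fisher, J. Math. Phys. **12**, 235 (1971).

[13] J. Borcea, P. Brändén, and T. M. Liggett, J. Amer. Math. Soc. **22**, 521 (2009).

[14] H. Kesten, J. Stat. Phys. **25**, 717 (1981); *Percolation Theory for Mathematicians* (Birkhäuser, Boston, 1982); Commun. Math. Phys. **109**, 109 (1987).
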